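\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\let\geq\geqslant
\let\leq\leqslant
\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\had}{\operatorname{had}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\title{\bfseries The $H$-Hadwiger Conjecture for\\ graphs with small separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph $H$, Seymour's \defn{$H$-Hadwiger Conjecture} says that every $H$-minor-free graph is $(|V(H)|-1)$-colourable. We prove it for every sufficiently large planar graph $H$, and more generally for all sufficiently large graphs in any class with strongly sublinear separators. Norin and Turcotte proved this under the extra assumptions that $H$ is bipartite and has bounded degree.

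The case $H=K_{s,t}$ was conjectured by Woodall and by Seymour. We prove it for $t\geq Cs$, where $C$ is an absolute constant. This improves the range $t\geq C(s\log s)^3$ of Kostochka [\emph{J. Graph Theory}, 2014]. Like his result, ours still holds when the side of size $s$ is made into a clique, and in that form a linear threshold is best possible.

The main ingredient is a relaxation of Hadwiger's Conjecture: every graph $G$ has a minor with $\chi(G)$ vertices whose independence number is at most an absolute constant.
\end{abstract}

\section{Introduction}\label{sec:intro}

Hadwiger~\cite{Hadwiger} conjectured in 1943 that every $K_k$-minor-free graph is $(k-1)$-colourable.\footnote{Graphs are finite and simple. We write $\chi(G)$, $\alpha(G)$ and $\omega(G)$ for the chromatic, independence and clique numbers of $G$, and $\had(G)$ for the order of a largest complete minor. For $X\subseteq V(G)$, put $\chi(X):=\chi(G[X])$ and $\alpha(X):=\alpha(G[X])$. The set $X$ is \defn{connected} if $G[X]$ is non-empty and connected. Two disjoint sets \defn{touch} if some edge joins them. Thus $H$ is a minor of $G$ if and only if $G$ has disjoint connected \defn{branch sets}, one for each vertex of $H$, such that the branch sets of adjacent vertices touch.} This was recently disproved~\cite{OpenAI}, so it is natural to ask which $k$-vertex graphs are forced as minors by chromatic number $k$. The question was raised earlier by Seymour~\cite{Seymour}, as one conjecture for each graph $H$; see also~\cite{NT,FS}.

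\begin{conj}[$H$-Hadwiger Conjecture]\label{conj:H}
Every $H$-minor-free graph is $(|V(H)|-1)$-colourable.
\end{conj}

The complete graph on $|V(H)|-1$ vertices shows that fewer colours never suffice. The most studied case is due to Woodall~\cite{Woodall} and Seymour.

\begin{conj}[Woodall--Seymour]\label{conj:WS}
Every $K_{s,t}$-minor-free graph is $(s+t-1)$-colourable.
\end{conj}

Conjecture~\ref{conj:WS} holds for $s\leq2$~\cite{Woodall,CRS}, and for $s=3$ and $t\geq6300$~\cite{KP10}. Let $K^*_{s,t}$ be obtained from $K_{s,t}$ by making the side of size $s$ into a clique. Kostochka~\cite{K10} proved Conjecture~\ref{conj:H} for $H=K^*_{s,t}$ when $t$ is large in terms of $s$, and later showed that $t=\Omega((s\log s)^3)$ suffices~\cite{K14}.

Among sparse graphs, Conjecture~\ref{conj:H} is easy for forests, and Hendrey and Wood~\cite{HW} proved it for the Petersen graph. A class has \defn{strongly sublinear separators} if it is closed under subgraphs and, for some $\beta<1$, its $n$-vertex members have balanced separators of order $O(n^\beta)$. Norin and Turcotte~\cite{NT} proved Conjecture~\ref{conj:H} for all sufficiently large bipartite graphs of bounded degree in such a class. In fact, they showed that $H$-minor-free graphs are then $(|V(H)|-2)$-degenerate, and that neither bipartiteness nor bounded degree can be dropped from this stronger statement.

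Our main theorem extends the colouring results of both Kostochka and Norin and Turcotte. Say that $H$ is \defn{$(s,r)$-separable} if there is a set $S$ of at most $s$ vertices such that every component of $H-S$ has at most $r$ vertices.

\begin{thm}\label{thm:main}
There is a constant $C$ such that if $H$ is a non-empty $(\alpha(H)/C,\ \alpha(H)^{1/C})$-separable graph, then every $H$-minor-free graph is $(|V(H)|-1)$-colourable.
\end{thm}

The graph $K^*_{s,t}$ is $(s,1)$-separable and has independence number $t$, which gives the following.

\begin{cor}\label{cor:WS}
If $s\geq1$ and $t\geq Cs$, then every $K^*_{s,t}$-minor-free graph is $(s+t-1)$-colourable. In particular, Conjecture~\ref{conj:WS} holds for $t\geq Cs$.
\end{cor}

For $K^*_{s,t}$ this is best possible apart from the value of $C$. Indeed, there are graphs $G$ with $\had(G)$ arbitrarily large and $\chi(G)>1.44\had(G)$~\cite{OpenAI}. Such a graph has no $K^*_{s,t}$-minor for $s:=\had(G)$ and $t:=\chi(G)-s>0.44s$.

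A class $\mathcal H$ is \defn{hyperfinite} if for each $\varepsilon>0$ there is $r(\varepsilon)$ such that every $H\in\mathcal H$ is $(\varepsilon|V(H)|,r(\varepsilon))$-separable. By the recursion of Lipton and Tarjan~\cite{LT}, every class with strongly sublinear separators is hyperfinite. This includes every proper minor-closed class~\cite{AST}. Each graph $H$ in a hyperfinite class has $\alpha(H)\geq|V(H)|/(2r(1/2))$. Taking $\varepsilon:=1/(2C\,r(1/2))$, we see that Theorem~\ref{thm:main} applies as soon as $H$ is large enough.

\begin{cor}\label{cor:planar}
The $H$-Hadwiger Conjecture holds for all but finitely many graphs $H$ in each hyperfinite class. In particular, it holds for all but finitely many planar graphs.
\end{cor}

Our next result places no restriction on $s$ and $r$. For example, it shows that $K^*_{s,t}$-minor-free graphs are $(t+O(s))$-colourable for all $s,t\geq1$.

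\begin{thm}\label{thm:approx}
There is a constant $C$ such that for all integers $s,r\geq1$ and every $(s,r)$-separable graph $H$, every $H$-minor-free graph $G$ satisfies $\chi(G)\leq|V(H)|+C(s+r^C)$.
\end{thm}

Both theorems rest on a relaxation of Hadwiger's Conjecture. For an integer $a\geq1$, let $\had_a(G)$ be the maximum number of vertices in a minor of $G$ with independence number at most $a$. So $\had_1(G)=\had(G)$. We show that the false inequality $\had_1(G)\geq\chi(G)$ becomes true when $1$ is replaced by a larger constant, with room to spare unless $\omega(G)$ is close to $\chi(G)$.

\begin{thm}\label{thm:alpha}
For each $\varepsilon\in(0,1]$ there is an integer $a$ such that every graph $G$ satisfies
\[ \had_a(G)\ \geq\ \chi(G)+(1-\varepsilon)\big(\chi(G)-\omega(G)\big). \]
\end{thm}

The coefficient $1-\varepsilon$ cannot be replaced by a constant greater than $1$, since there are $n$-vertex graphs with $\alpha=2$ and $\omega=o(n)$, and these have $n\leq2\chi$.

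\textbf{Outline.}
Section~\ref{sec:context} describes the methods and their origins. We prove Theorem~\ref{thm:alpha} in Section~\ref{sec:alpha}, and deduce Theorem~\ref{thm:approx} in Section~\ref{sec:dom}. Section~\ref{sec:clique} treats graphs whose clique number is close to their chromatic number, and completes the proof of Theorem~\ref{thm:main}.

\subsection{Methods and Related Results}\label{sec:context}

Our starting point is the argument of Duchet and Meyniel~\cite{DM}, which repeatedly deletes a small connected dominating set. The deleted sets form a \defn{dominating model} in the sense of Illingworth and Wood~\cite{IW}. Kawarabayashi, Wood and Yip~\cite{KWY}, following~\cite{KPT}, build such a model while holding a maximum clique in reserve. The feature that we exploit is that every vertex left over has a neighbour in every deleted set. So the deleted sets can represent a separator $S$ of $H$, and $H-S$ can be placed anywhere in what remains. Each vertex of $S$ costs up to $2\alpha-1$ vertices, which is why we first pass to a minor with bounded independence number.

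The proof of Theorem~\ref{thm:alpha} uses the linear Hadwiger theorem of Norin and Steiner~\cite{NS} as a black box. Its division into cases is related to the chromatic separability of Delcourt and Postle~\cite{DP}. In the inseparable case we approximate $\chi$ by a measure, using a theorem of Kalton and Roberts~\cite{KR}, and apply the weighted form of the Duchet--Meyniel argument due to Reed and Seymour~\cite{ReedSeymour}.

Bounds on average degree give approximate versions of Conjecture~\ref{conj:WS} when $s=O(t/\log t)$. Refining a theorem of K\"uhn and Osthus~\cite{KO}, Kostochka and Prince~\cite{KP12} showed that average degree $t+8s\log_2s$ forces a $K^*_{s,t}$-minor if $t/\log_2t\geq1000s$. However, Corollary~\ref{cor:WS} does not follow from degeneracy: when $t/s$ is fixed and $s$ is large, it is false for list colouring~\cite{FS}.

\section{Minors with bounded independence number}\label{sec:alpha}

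This section uses two known results. An explicit constant in the first was given by Postle and Wood~\cite{PW}.

\begin{thm}[Norin and Steiner~\cite{NS}]\label{thm:linear}
There is a constant $C_0$ such that $\chi(G)\leq C_0\had(G)$ for every graph $G$.
\end{thm}

\begin{thm}[Kalton and Roberts~\cite{KR}]\label{thm:KR}
Let $f$ be a real function on the subsets of a finite set $V$, with $f(\varnothing)=0$ and $|f(X\cup Y)-f(X)-f(Y)|\leq\lambda$ for all disjoint $X,Y\subseteq V$. Then there is $\mu:V\to\mathbb R$ such that $|f(X)-\mu(X)|\leq45\lambda$ for all $X\subseteq V$.
\end{thm}

Here and below, $\mu(X):=\sum_{v\in X}\mu(v)$. Note also that for disjoint $X,Y\subseteq V(G)$,
\begin{equation}\label{eq:super}
\had_{a+a'}(G)\geq\had_a(G[X])+\had_{a'}(G[Y]).
\end{equation}

Fix $\eta:=10^{-4}$. A set $X\subseteq V(G)$ is \defn{additive} if
\[ \chi(X_1)+\chi(X_2)+\chi(X_3)\leq(1+\eta)\chi(X) \]
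for every partition of $X$ into three possibly empty sets. We first reduce to additive sets.

\begin{lem}\label{lem:split}
For each $M\geq1$ there are $a$ and $\delta\in(0,1)$ such that every graph $G$ with $\chi(G)=m\geq1$ satisfies $\had_a(G)\geq Mm$ or has an additive set $X$ with $\chi(X)\geq\delta m$.
\end{lem}

\begin{proof}
Define $p>1$ by $3^{p-1}=1+\eta/2$, and choose $\delta\in(0,1)$ with $\delta^{1-p}\geq C_0M$. Suppose that no additive set has chromatic number at least $\delta m$.

We claim that every set $X$ with $\chi(X)\geq\eta\delta m/4$ has disjoint subsets $Y_1,\dots,Y_n$ such that
\[ \eta\delta m/4\leq\chi(Y_j)<\delta m\ \text{ for each $j$}\qquad\text{and}\qquad\sum_j\chi(Y_j)^p\geq\chi(X)^p. \]
We use induction on $|X|$. If $\chi(X)<\delta m$, take $Y_1:=X$. Otherwise $X$ can be partitioned into three sets whose chromatic numbers sum to more than $(1+\eta)\chi(X)$. Each is a proper subset of $X$. Discard those with chromatic number less than $\eta\chi(X)/4$. At most two are discarded, so the chromatic numbers of the others sum to at least $(1+\eta/2)\chi(X)$. By convexity, their $p$-th powers sum to at least $3^{1-p}(1+\eta/2)^p\chi(X)^p\geq\chi(X)^p$. Applying induction to each of these sets proves the claim.

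For $X=V(G)$ we obtain $\sum_j\chi(Y_j)\geq m^p/(\delta m)^{p-1}\geq C_0Mm$. Some subfamily of at most $a:=\lceil4C_0M/(\eta\delta)\rceil$ sets already has sum at least $C_0Mm$. Theorem~\ref{thm:linear} and \eqref{eq:super} now give $\had_a(G)\geq Mm$.
\end{proof}

The next two lemmas are essentially due to Reed and Seymour~\cite{ReedSeymour}. We prove them in the form that we need.

\begin{lem}\label{lem:minimal}
Let $T$ be an inclusion-minimal connected set meeting each of $N_1,\dots,N_n\subseteq V(G)$, and let $Z$ be an induced cycle in $G[T]$. Then there are distinct indices $i(v)$ and disjoint induced paths $P_v$ in $G[T]$, for $v\in V(Z)$, such that:
\begin{enumerate}[label=(\arabic*)]
\item $P_v$ starts at $v$, and the only edges between different paths are those of $Z$;
\item the last vertex of $P_v$ is the only vertex of $\bigcup_uV(P_u)$ in $N_{i(v)}$.
\end{enumerate}
\end{lem}

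\begin{proof}
For $v\in V(Z)$, let $K_v$ be the vertex set of the component of $G[T]-v$ containing $Z-v$, and let $T_v:=T\setminus K_v$. Then $T_v$ is connected, and $v$ is its only vertex with a neighbour in $K_v$. If $u\in V(Z)\setminus\{v\}$, then $T_u$ is connected, contains $u$ and avoids $v$, so $T_u\subseteq K_v$. Hence the sets $T_v$ are disjoint and are joined only by edges of $Z$. By minimality, $K_v$ misses some set $N_{i(v)}$, so $\varnothing\neq T\cap N_{i(v)}\subseteq T_v$. Let $P_v$ be a shortest path in $G[T_v]$ from $v$ to $N_{i(v)}$.
\end{proof}

Given $w:V(G)\to\mathbb R_{\geq0}$, an \defn{egg} is a connected set $D$ containing an independent set of weight at least $w(D)/2$.

\begin{lem}\label{lem:eggs}
For every graph $G$ and $w:V(G)\to\mathbb R_{\geq0}$, there is a union $Z$ of at most $\had(G)$ eggs such that each component of $G-Z$ has weight at most $w(V(G))/2$.
\end{lem}

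\begin{proof}
Suppose not. Then for all disjoint, pairwise touching eggs $D_1,\dots,D_n$, where $n\geq0$, exactly one component of $G-\bigcup_iD_i$ has weight greater than $w(V(G))/2$. Let $A$ be its vertex set. Choose the eggs with $|A|$ minimum, and then with $n$ minimum. For each $i$, the set $N_i$ of vertices in $A$ with a neighbour in $D_i$ is then non-empty. Let $T\subseteq A$ be a minimal connected set meeting every $N_i$.

If $G[T]$ is bipartite, then $T$ is an egg touching every $D_i$, and adding it decreases $|A|$. So $G[T]$ has an induced odd cycle. Apply Lemma~\ref{lem:minimal}. The cycle has an edge $uv$ with $|V(P_u)|\equiv|V(P_v)|\pmod2$. Joining $P_u$ and $P_v$ gives an induced path $P=p_1\dots p_{2\ell}$ and indices $i,j$ with $V(P)\cap N_i=\{p_1\}$ and $V(P)\cap N_j=\{p_{2\ell}\}$. Reversing $P$ if necessary, we may assume that $\{p_2,p_4,\dots,p_{2\ell}\}$ carries at least half the weight of $P$. This set is independent and has no neighbour in $D_i$. So $D_i\cup V(P)$ is an egg, and using it in place of $D_i$ decreases $|A|$, a contradiction.
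\end{proof}

\begin{lem}\label{lem:additive}
For each $M\geq1$ there is an integer $a$ with the following property. If $V(G)$ is additive and $\chi(G)=m\geq1$, then $\had_a(G)\geq Mm$, or some $X\subseteq V(G)$ has $\alpha(X)\leq a$ and $|X|\geq m/20$.
\end{lem}

\begin{proof}
Let $\theta:=1/(100M)$, $a:=\lceil500/\theta\rceil$ and $V:=V(G)$. We may assume that $\had(G)<Mm$. For disjoint $X,Y\subseteq V$,
\[ \chi(X\cup Y)\leq\chi(X)+\chi(Y)\leq(1+\eta)m-\chi(V\setminus(X\cup Y))\leq\chi(X\cup Y)+\eta m. \]
Apply Theorem~\ref{thm:KR} to $\chi$ with $\lambda=\eta m$. The set of vertices where $\mu$ is negative has $\mu$-weight at least $-45\eta m$. So $w:=\max\{\mu,0\}$ satisfies
\begin{equation}\label{eq:measure}
|\chi(X)-w(X)|\leq90\eta m\leq m/100\qquad\text{for all }X\subseteq V.
\end{equation}

\textbf{Claim.} Let $\mathcal D$ be a family of disjoint connected sets, where each $D\in\mathcal D$ contains an independent set $I_D$ with $w(I_D)\geq\theta/4$. Then there is $\mathcal D'\subseteq\mathcal D$, with no $a+1$ pairwise non-touching members, such that $\sum_{D\in\mathcal D\setminus\mathcal D'}w(I_D)\leq m/50$.

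To see this, repeatedly remove $a+1$ pairwise non-touching members from $\mathcal D$. Since $|\mathcal D|\leq4w(V)/\theta\leq5m/\theta$, there are at most $m/100$ rounds. The sets $I_D$ removed in one round have an independent union. So the union of all removed sets $I_D$ has chromatic number at most $m/100$, and the claim follows from \eqref{eq:measure}.

Let $U:=\{v\in V:w(v)>\theta\}$. If $w(U)\geq m/10$, apply the claim to the singletons of $U$. This gives $X\subseteq U$ with $\alpha(X)\leq a$ and $w(X)\geq0.08m$. By \eqref{eq:measure}, $|X|\geq\chi(X)\geq m/20$, as required. So assume that $w(U)<m/10$.

Call a connected set \defn{good} if it has weight at most $3\theta$ and contains an independent set of weight at least $\theta/4$. Let $\mathcal D$ be a maximal family of disjoint good subsets of $V\setminus U$, and let $W:=V\setminus(U\cup\bigcup\mathcal D)$.

We show that every egg $D\subseteq W$ has $w(D)<\theta$. Suppose that $w(D)\geq\theta$, and take a rooted spanning tree of $G[D]$. While the tree has weight greater than $3\theta$, choose a deepest vertex $v$ whose proper descendants have total weight at least $\theta$. Each subtree rooted at a child of $v$ has weight less than $2\theta$. So a minimal collection of these subtrees with total weight at least $\theta$ has total weight less than $2\theta$. Record its vertices together with $v$, and delete the collection from the tree. At the end, record the vertex set of the remaining tree. This covers $D$ by at most $w(D)/\theta+1\leq2w(D)/\theta$ connected sets of weight at most $3\theta$. Since $D$ is an egg, one of them is good, contradicting the maximality of $\mathcal D$.

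By Lemma~\ref{lem:eggs} applied to $G[W]$, there is $Z\subseteq W$ with $w(Z)\leq\theta Mm=0.01m$ such that each component of $G[W\setminus Z]$ has weight at most $w(V)/2\leq0.505m$. Applying \eqref{eq:measure} to each component gives $\chi(W\setminus Z)\leq0.515m$, and applying it once more gives $w(W\setminus Z)\leq0.525m$. Therefore
\[ 3\theta|\mathcal D|\geq w\Big(\bigcup\mathcal D\Big)\geq(0.99-0.1-0.01-0.525)m>0.3m. \]
The claim removes at most $0.08m/\theta$ members of $\mathcal D$, so $|\mathcal D'|\geq0.02m/\theta\geq Mm$. Contracting the members of $\mathcal D'$ shows that $\had_a(G)\geq Mm$.
\end{proof}

Applying Lemma~\ref{lem:split}, and then Lemma~\ref{lem:additive} with $M/\delta$ in place of $M$, gives the following.

\begin{cor}\label{cor:dichotomy}
For each $M\geq1$ there are $a_0$ and $c>0$ such that every non-empty graph $G$ satisfies $\had_{a_0}(G)\geq M\chi(G)$ or has a set $X$ with $\alpha(X)\leq a_0$ and $|X|\geq c\chi(G)$.
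\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:alpha}]
Let $\gamma:=\varepsilon/8$. Take $a_0$ and $c$ from Corollary~\ref{cor:dichotomy} with $M=2/\gamma$, and let $a:=a_0\lceil2/(c\gamma)\rceil+1$. Let $Q$ be a maximum clique of $G$, and put $B:=G-Q$, $m:=\chi(B)$ and $q:=\chi(G)-|Q|$. Then $q\leq m$. We must show that $\had_a(G)\geq|Q|+(2-\varepsilon)q$, so we may assume that $m\geq1$. By \eqref{eq:super}, we may also assume that $\had_{a-1}(B)<2m$.

Start with $X:=\varnothing$. While $|X|<2m$ and $\chi(B-X)\geq\gamma m$, apply Corollary~\ref{cor:dichotomy} to $B-X$. Its first outcome is excluded, so we can add to $X$ a set of at least $c\gamma m$ new vertices with independence number at most $a_0$. This stops within $\lceil2/(c\gamma)\rceil$ steps. So $\alpha(X)\leq a-1$, which implies $|X|<2m$. Hence $\chi(B-X)<\gamma m$, and so $|X|\geq\chi(X)\geq m/2$.

Colour $Q\cup X$ by giving one colour to each of a maximal family of disjoint non-adjacent pairs, and one colour to each remaining vertex. The remaining vertices form a clique, so $\chi(Q\cup X)\leq(|Q|+|X|+\omega(G))/2=|Q|+|X|/2$. Therefore
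\[ q\leq|X|/2+\gamma m\leq(1/2+2\gamma)|X|. \]
Thus $|X|\geq(2-\varepsilon)q$, and $G[Q\cup X]$ is the required minor.
\end{proof}

\section{Connectivity and dominating models}\label{sec:dom}

The minor given by Theorem~\ref{thm:alpha} may be disconnected. We first show that if $G$ is highly connected, then this can be repaired at a small cost. The next proof adapts a contraction argument that Robertson and Seymour~\cite{GM13} used for complete minors.

\begin{lem}\label{lem:link}
Let $p\geq1$, let $G$ be $p$-connected, and let $J_1,J_2$ be non-empty graphs with minimum degree greater than $2p$ whose disjoint union is a minor of $G$. Then $G$ has a minor obtained from this union by deleting at most $p$ vertices from each $J_i$ and adding a matching of size $p$ between the two remaining graphs.
\end{lem}

\begin{proof}
Let $\mathcal A$ and $\mathcal B$ be the families of branch sets of $J_1$ and $J_2$. A \defn{separation} is a pair $(U,W)$ with $U\cup W=V(G)$ and no edge between $U\setminus W$ and $W\setminus U$. Its \defn{order} is $|U\cap W|$. Call it a \defn{split} if every member of $\mathcal A$ meets $U$ and every member of $\mathcal B$ meets $W$. In a split of order less than $p$, some member of $\mathcal A$ would lie in $U\setminus W$ and some member of $\mathcal B$ in $W\setminus U$. Since $G$ is $p$-connected,
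\begin{equation}\label{eq:split}
\text{every split has order at least $p$.}
\end{equation}
From now on we use \eqref{eq:split} in place of connectivity. Contract edges inside branch sets for as long as \eqref{eq:split} is preserved, and keep the same notation. Call a split of order $p$ \defn{tight}. Contracting any further edge inside a branch set creates a split of order less than $p$. So both ends of that edge lie in $U\cap W$ for some tight split $(U,W)$.

Let $(U,W)$ and $(U',W')$ be tight. Each $T\in\mathcal A$ touches more than $2p$ members of $\mathcal A$. One of them avoids both $U\cap W$ and $U'\cap W'$, and so lies in $(U\setminus W)\cap(U'\setminus W')$. Hence $T$ meets $U\cap U'$. Thus $(U\cap U',W\cup W')$ is a split, and by symmetry so is $(U\cup U',W\cap W')$. Their orders sum to $2p$, so both are tight.

If a tight split exists, let $U_0$ be the intersection of the sets $U$, and $W_0$ the union of the sets $W$, over all tight splits $(U,W)$. Then $(U_0,W_0)$ is tight. Every non-singleton member of $\mathcal A$ meets both $U_0$ and $W_0$, and therefore meets $U_0\cap W_0$. So in any case at most $p$ members of $\mathcal A$ are not singletons. The same holds for $\mathcal B$.

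Let $A$ and $B$ be the unions of the singleton members of $\mathcal A$ and $\mathcal B$. Suppose that a separation $(U,W)$ of order less than $p$ has $A\subseteq U$ and $B\subseteq W$. Each member of $\mathcal A$ has more than $p$ neighbours in $A$, so it has a neighbour in $U\setminus W$, and thus meets $U$. Likewise each member of $\mathcal B$ meets $W$. This contradicts \eqref{eq:split}. By Menger's Theorem there are $p$ disjoint paths from $A$ to $B$ with no internal vertex in $A\cup B$. Contracting each path to an edge gives the required minor.
\end{proof}

\begin{lem}\label{lem:connected}
Let $a,d\geq1$ be integers, and let $\ell:=(3a)^ad$. If $G$ is $\ell$-connected and $\had_a(G)>\ell$, then $G$ has a $d$-connected minor $J$ with $\alpha(J)\leq a$ and $|V(J)|\geq\had_a(G)-\ell$.
\end{lem}

\begin{proof}
Let $d_n:=(3a)^{n-1}d$. Start with a minor attaining $\had_a(G)$. While some component can be disconnected by deleting fewer than $d_a$ vertices, delete them. There are never more than $a$ components, so this happens fewer than $a$ times. Then delete every component with at most $d_a$ vertices. At most $2ad_a$ vertices have been lost. What remains has $n$ components, for some $n\in\{1,\dots,a\}$, and each is $d_n$-connected.

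If $n\geq2$, apply Lemma~\ref{lem:link} with $p:=d_n/3=ad_{n-1}$, taking one component as $J_1$ and the rest as $J_2$. What is left of each component is $2p$-connected. At least $d_{n-1}$ edges of the matching go to the same component of $J_2$; keep only these. We obtain a minor of $G$ with $n-1$ components, each $d_{n-1}$-connected. Its independence number is still at most $a$, and at most $2p\leq d_a$ more vertices have been lost. Repeat until $n=1$. The total loss is at most $3ad_a=\ell$.
\end{proof}

We can now find $H$ by means of a dominating model. A set $T\subseteq V(G)$ is \defn{dominating} if every vertex outside $T$ has a neighbour in $T$.

\begin{lem}[Duchet and Meyniel~\cite{DM}; see also~\cite{KWY}]\label{lem:DM}
Every non-empty connected graph $G$ has a connected dominating set of size at most $2\alpha(G)-1$.
\end{lem}

\begin{lem}\label{lem:embed}
Let $a,s,r\geq1$ be integers, let $K:=2a((3a)^a+1)$, and let $b:=Ks+r^a$. Let $H$ be an $(s,r)$-separable graph with $k$ vertices. If $G$ is $b$-connected and $\had_a(G)\geq k+b$, then $H$ is a minor of $G$.
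\end{lem}

\begin{proof}
By Lemma~\ref{lem:connected}, $G$ has a $2as$-connected minor $J$ with $\alpha(J)\leq a$ and $|V(J)|\geq k+2as+r^a$. For $i=1,\dots,s$, let $T_i$ be a connected dominating set of $J-(T_1\cup\dots\cup T_{i-1})$ of size at most $2a-1$. It exists by Lemma~\ref{lem:DM}, since fewer than $2as$ vertices have been deleted. The sets $T_i$ pairwise touch. The set $R$ of remaining vertices has size at least $k+r^a$, and each vertex of $R$ has a neighbour in each $T_i$.

Let $S$ witness that $H$ is $(s,r)$-separable, and represent the vertices of $S$ by distinct sets $T_i$. By the Erd\H{o}s--Szekeres bound on Ramsey numbers, any $r^a\geq\binom{r+a-1}{a}$ vertices of $J$ include a clique of size $r$. So the components of $H-S$ can be placed, one at a time, on disjoint cliques in $R$.
\end{proof}

A graph is \defn{$k$-contraction-critical} if it has chromatic number $k$ and all its proper minors are $(k-1)$-colourable. Every graph with chromatic number at least $k$ has such a minor.

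\begin{thm}[Kawarabayashi~\cite{Kawa}]\label{thm:Kawa}
Every $k$-contraction-critical graph other than $K_k$ is $\lceil2k/27\rceil$-connected.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Take $a$ from Theorem~\ref{thm:alpha} with $\varepsilon=1$, and define $k$ and $b$ as in Lemma~\ref{lem:embed}. It suffices to show that $\chi(G)<k+14b$. Otherwise we may assume that $G$ is $(k+14b)$-contraction-critical. Since $G$ is $H$-minor-free, it is not complete, so it is $b$-connected by Theorem~\ref{thm:Kawa}. But $\had_a(G)\geq\chi(G)\geq k+b$, contrary to Lemma~\ref{lem:embed}.
\end{proof}

\section{Graphs with a large clique}\label{sec:clique}

The surplus in Theorem~\ref{thm:alpha} pays for the loss in Lemma~\ref{lem:embed}, unless $\omega(G)$ is close to $\chi(G)$. In that case we use the following lemma, which loses no vertices at all.

\begin{lem}\label{lem:clique}
Let $Q$ be a clique in a graph $G$. Suppose that $\chi(G)=|Q|+q$ with $q\geq1$, and let $m:=\chi(G-Q)$. Then $G$ has a minor consisting of a clique of size $|Q|$ and $q$ further vertices that have at least $\lfloor|Q|/4\rfloor-14m$ common neighbours in this clique.
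\end{lem}

We try to colour $G$, using the vertices of $Q$ as colours. Three quarters of these colours are each kept inside a connected set. Sets from different quarters may overlap, but sets from the same quarter are disjoint, so that each quarter supplies a family of branch sets. The colouring can only get stuck at a vertex adjacent to almost all sets in one family. If this happens often, then we have the minor. Otherwise the exceptional vertices can be coloured from the fourth quarter, using the on-line matching argument of Feldman, Friedman and Pippenger~\cite{FFP}.

\begin{proof}
Suppose that there is no such minor. Note that $q\leq m$. Partition $Q$ into sets $Q_0,Q_1,Q_2,Q_3$, each of size at least $\lfloor|Q|/4\rfloor$.

\emph{Step 1: colours for exceptional vertices.}
For $Y\subseteq V(G)\setminus Q$, let $L(Y)$ be the set of vertices in $Q_0$ with a non-neighbour in $Y$. Choose $F\subseteq V(G)\setminus Q$ maximal subject to $|F|<q$ and $|L(F)|\leq2|F|$. Let $W:=V(G)\setminus(Q\cup F)$ and $L'(Y):=L(Y)\setminus L(F)$. Then
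\begin{equation}\label{eq:expand}
|L'(Y)|\geq2|Y|\qquad\text{for all $Y\subseteq W$ with $|Y|\leq6q$.}
\end{equation}
Indeed, otherwise $|L(F\cup Y)|\leq2|F\cup Y|\leq14q$, and $|F\cup Y|\geq q$ by the maximality of $F$. Then $Q$ and any $q$ vertices of $F\cup Y$ give the required minor.

Let $X\subseteq W$, and let $\varphi:X\to Q_0$ be injective with $\varphi(x)\in L'(\{x\})$ for each $x\in X$. For $Y\subseteq W$, define
\[ \sigma(Y):=|L'(Y)\setminus\varphi(X)|-|Y\setminus X|. \]
Call $\varphi$ \defn{safe} if $\sigma(Y)\geq0$ whenever $|Y|\leq6q$. The empty map is safe by \eqref{eq:expand}.

\textbf{Claim.} If $\varphi$ is safe, $|X|<3q$ and $x\in W\setminus X$, then $\varphi$ extends to a safe map on $X\cup\{x\}$.

To see this, call $Y$ \defn{critical} if $|Y|\leq6q$ and $\sigma(Y)=0$. By \eqref{eq:expand}, such a set satisfies $0=\sigma(Y)\geq|Y|-|X|$, so $|Y|<3q$. Since $\sigma$ is submodular and $\varphi$ is safe, the union of two critical sets is critical. Hence the union $Y^*$ of all critical sets avoiding $x$ is critical. As $\sigma(Y^*\cup\{x\})\geq0$, some element of $L'(\{x\})$ lies outside $\varphi(X)\cup L'(Y^*)$. Let this be $\varphi(x)$. The value $\sigma(Y)$ is unchanged if $x\in Y$ or $Y\subseteq Y^*$, and otherwise it decreases by at most $1$. This proves the claim.

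\emph{Step 2: partial colourings.}
Our palette consists of the elements of $Q$ and $q-1$ new colours. Colour each $u\in Q$ with $u$, and give the vertices of $F$ distinct new colours. Consider a proper partial colouring $c$ extending this, and the vertex set $A$ of a component of the uncoloured subgraph, such that $c$ cannot be properly extended to $A$. For $u\in Q\setminus Q_0$, let $N_u$ be the set of vertices in $A$ with a neighbour of colour $u$. Call $u$ \defn{active} if $N_u\neq\varnothing$. Fewer than $m$ colours in $Q\setminus Q_0$ are inactive, since otherwise they could be used to colour $A$.

A \defn{state} consists of such a pair $(c,A)$, connected sets $T_u$ for $u\in Q\setminus Q_0$, and a partition $X_1,X_2,X_3$ of the set $X$ of vertices in $W$ with colours in $Q_0$, such that:
\begin{enumerate}[label=(\arabic*)]
\item $T_u$ contains every vertex of colour $u$, all its vertices have colours in $Q\setminus Q_0$, and $T_u\cap Q=\{u\}$;
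\item for each $i\in\{1,2,3\}$, the sets $T_u$ with $u\in Q_i$ are pairwise disjoint;
\item for each $i\in\{1,2,3\}$, every vertex of $X_i$ has a neighbour of each active colour in $Q_i$;
\item the restriction of $c$ to $X$ is safe.
\end{enumerate}
The palette has fewer than $\chi(G)$ colours, so there is a state in which only $Q\cup F$ is coloured and $T_u=\{u\}$ for each $u$. Choose a state with $|A|$ minimum.

If $|X_i|\geq q$, then the required minor is given by the sets $T_u$ for $u\in Q_i$, the vertices of $Q\setminus Q_i$, and $q$ vertices of $X_i$. Hence $|X|<3q$.

\emph{Step 3: extending the colouring.}
We properly colour a non-empty subset of $A$, using only active colours or colours in $Q_0$, while preserving (1)--(4). Since $c$ does not extend to $A$, the new colouring fails to extend to some component of the rest of $A$. No inactive colour becomes active when we pass to this component. So we obtain a state contradicting the minimality of $|A|$.

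\emph{Case 1: for some $i\in\{1,2,3\}$, a vertex $x\in A$ lies in $N_u$ for every active $u\in Q_i$.}
Colour $x$ as in the claim, and add it to $X_i$.

\emph{Case 2: there is no such vertex.}
Among all active $u$ and all connected sets $D\subseteq A\setminus N_u$, choose a pair $(u_1,D)$ with $|D|$ maximum. By symmetry, assume that $u_1\in Q_1$. Since $A$ is connected and $N_{u_1}\neq\varnothing$, some $z\in A\setminus D$ has a neighbour in $D$. By maximality, $z\in N_{u_1}$. As Case~1 does not apply to $z$, there are active colours $u_2\in Q_2$ and $u_3\in Q_3$ with $z\notin N_{u_2}\cup N_{u_3}$. The connected set $D\cup\{z\}$ is larger than $D$, so it meets both $N_{u_2}$ and $N_{u_3}$.

Let $T\subseteq D\cup\{z\}$ be a minimal connected set meeting $N_{u_1}$, $N_{u_2}$ and $N_{u_3}$. Then $T\cap N_{u_1}=\{z\}$. Give each $v\in T$ the list $\{u_j:v\notin N_{u_j}\}$. We show that $G[T]$ can be coloured from these lists.
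\begin{itemize}
\item Suppose that $G[T]$ is a tree. Vertices in $N_{u_2}\cap N_{u_3}$ have the list $\{u_1\}$, and all other lists have size at least $2$. If $T$ meets $N_{u_2}\cap N_{u_3}$, then by minimality a shortest path in $G[T]$ from $z$ to this set covers $T$. So at most one list has size $1$. Root the tree at that vertex if it exists, and colour greedily from the root.
\item Otherwise $G[T]$ has an induced cycle. By Lemma~\ref{lem:minimal} it is a triangle, and by minimality the three paths given by that lemma cover $T$. Name them $P_1,P_2,P_3$, so that only $P_j$ meets $N_{u_j}$. Colour $P_j$ alternately with $u_{j+1}$ and $u_{j+2}$ (indices modulo $3$), starting with $u_{j+1}$ on the triangle.
\end{itemize}
Extend $c$ by this colouring, and add all of $T$ to each of $T_{u_1}$, $T_{u_2}$ and $T_{u_3}$. These sets stay connected, since $T$ meets each $N_{u_j}$. Property~(2) is preserved, since $T$ was uncoloured and $u_1,u_2,u_3$ lie in different sets $Q_i$. This completes the proof.
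\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $a$ so that Theorem~\ref{thm:alpha} holds for $\varepsilon=1/2$ with $a-1$ in place of $a$. Define $K$ as in Lemma~\ref{lem:embed}, and let $C:=\max\{2000K,\,2000^2\}$. Let $k:=|V(H)|$. If $\alpha(H)<C$, then $\alpha(H)/C<1$ and $\alpha(H)^{1/C}<2$, so $H$ is edgeless and the result is trivial. Otherwise let $s:=\lfloor\alpha(H)/C\rfloor\geq1$ and $r:=\lfloor\alpha(H)^{1/C}\rfloor\geq1$. Since $C\geq2a$,
\[ b:=Ks+r^a\leq\frac{K\alpha(H)}{C}+\sqrt{\alpha(H)}\leq\frac{\alpha(H)}{1000}\leq\frac{k}{1000}. \]

Suppose that the theorem fails. Then some $k$-contraction-critical graph $G$ is $H$-minor-free. Let $Q$ be a maximum clique of $G$, and let $q:=k-|Q|$. Then $q\geq1$, and $G$ is $b$-connected by Theorem~\ref{thm:Kawa}. So $\had_a(G)<k+b$ by Lemma~\ref{lem:embed}. On the other hand, Theorem~\ref{thm:alpha} applied to $G$ and to $G-Q$, together with \eqref{eq:super}, gives
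\[ \had_a(G)\geq k+q/2\qquad\text{and}\qquad\had_a(G)\geq k-q+\chi(G-Q). \]
Hence $q<2b$ and $\chi(G-Q)<3b$. By Lemma~\ref{lem:clique}, $G$ has a minor $J$ consisting of a clique of size $k-q$ and $q$ further vertices, whose number of common neighbours in the clique is at least
\[ \lfloor(k-q)/4\rfloor-42b\geq k/4-44b\geq k/5. \]

Let $S$ witness that $H$ is $(s,r)$-separable. Greedily divide the components of $H-S$ into at most ten groups, each with at most $k/10+r$ vertices in total. Since $(\alpha(H)-s)/10\geq2b>q$, some group contains an independent set $I$ of size $q$. Then $|N_H(I)|\leq k/10+r+s\leq k/5$. Map $I$ to the $q$ further vertices of $J$, map $N_H(I)$ into their common neighbourhood in the clique, and map the other vertices of $H$ to the rest of the clique. This shows that $H$ is a subgraph of $J$, a contradiction.
\end{proof}

\section{Open Problems}

Three questions are left open by this work.
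\begin{enumerate}[label=(\arabic*)]
\item Our constant $C$ is very large, and we do not prove Conjecture~\ref{conj:WS} in the range $s\leq t<Cs$. Does Corollary~\ref{cor:WS} hold with $C=1$?
\item What is the least $a$ such that $\had_a(G)\geq\chi(G)$ for every graph $G$? It is at least $2$ by~\cite{OpenAI}.
\item Does the $H$-Hadwiger Conjecture hold for all sufficiently large cubic graphs $H$? Theorem~\ref{thm:main} does not apply to good expanders.
\end{enumerate}

\end{document}
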